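\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Av}{\mathop{\mathsf{Av}}\nolimits}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\wh}[1]{\widehat{#1}}

\begin{document}
\title{Spin Glass Order in Laminated and Quantum Edwards--Anderson Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study laminated models whose layer is an Ising spin glass and
satisfies no Peierls condition. For layers of dimension $d\geq3$ with independent couplings of
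bounded density, spin glass long-range order is proved at any temperature, once the layers are
coupled strongly enough. The estimates survive the limit of continuous time. They show that the
ground state of the nearest neighbour Edwards--Anderson model on $\Z^d$, $d\geq3$, has spin glass
order in a weak transverse field.
\end{abstract}

\section{Introduction}

This paper concerns the existence of a spin glass phase in the quantum Edwards--Anderson model.
This is the Ising model on $\Z^d$ with independent random nearest neighbour couplings \cite{EA},
placed in a transverse field $\Gamma$. Simulations \cite{GBH,RY,BGMP}, droplet theory \cite{TH} and
experiments on quantum annealers \cite{King} indicate that the ground state is a spin glass for
$\Gamma$ below a positive critical value. As far as we know, this has not been proved in any
dimension $d\geq2$. Order has been established for the mean-field version of the model \cite{LMRW}
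and for random ferromagnets, where there is no frustration \cite{AKN}. For classical spin glasses it
is known on hierarchical lattices \cite{CE,Pei}. The contour expansions in $\Gamma$ of
\cite{BKU,DFF} require the Peierls condition, which fails here. Indeed, Chatterjee \cite{Ch} proved
that the Gaussian model at $\Gamma=0$ has macroscopic excitations whose energy is negligible
compared with their boundary, and that its ground state is chaotic under small changes of the
couplings.

We prove the existence of the spin glass phase for all $d\geq3$ and all coupling distributions with
a bounded density, the Gaussian one included. We work with the laminated models of Pechersky, Petrova
and Pirogov \cite{PPP}. They stack copies of a lattice model, join them by a strong Potts
interaction, and aggregate the spins into vertical columns of height $l$. The height is so large
that the horizontal energy acts at a low effective temperature $1/(\beta l)$, and the vertical
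interaction is so strong that a column seldom varies. Given the Peierls condition, one value of $l$
brings the model within the Pirogov--Sinai theory \cite{PS}. In a spin glass the energy differences
have no positive lower bound, and we use a parameter analogous to $l$, different for each horizontal scale. This is
possible because an average over many spins varies along the vertical axis much more slowly than a
single spin. In place of the Peierls condition we use an estimate showing that the random couplings
seldom leave many different states at nearly the same energy.

The models are defined in Section 2 and the results are stated in Section 3. The laminated model is
treated in Section 4. In Section 5 we pass to the quantum model and list the cases that remain open.

\section{Definitions}

For a finite set $A\subset\Z^d$ let $|A|$ be its cardinality and $\wh A$ the set of nearest
neighbour bonds with both ends in $A$. Spins take the values $\pm1$, and
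$\sigma_e=\sigma_i\sigma_j$ for a bond $e=\{i,j\}$. We write $\mu(f)$ for the mean of a function
$f$ under a distribution $\mu$, and $|v|$ for the Euclidean norm of a vector $v$.

\subsection{Horizontal model}

Let $\Lambda\subset\Z^d$ be a $d$-dimensional cube and $\Omega=\{-1,1\}^\Lambda$. The horizontal
Hamiltonian is
\begin{equation}\label{Hg}
H_g(\sigma)=-\sum_{e\in\wh\Lambda}J_e\sigma_e+H^0(\sigma),\qquad\sigma\in\Omega .
\end{equation}
The couplings $J_e$ are independent random variables with densities bounded by $1$. Any other bound
is reduced to this one by a change of the unit of energy. Expectation over the couplings is denoted
by $\E$.

The term $H^0$ is an arbitrary non-random real function on $\Omega$. The choice $H^0=0$ gives the
Edwards--Anderson model with free boundary conditions. Fixed and periodic boundary conditions are
included as well, by conditioning on the couplings of the additional bonds.

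\subsection{Vertical model}

As in \cite{PPP}, two vertically adjacent spins have energy $0$ if they agree and $\lambda>0$ if
they differ. At inverse temperature $\beta>0$ put $t=e^{-\beta\lambda}$. The Boltzmann factor
between two adjacent layers is
$$
P(\sigma,\sigma')=t^{\,|\{i\in\Lambda:\ \sigma_i\neq\sigma'_i\}|}.
$$
As an operator on $\R^\Omega$ with the standard scalar product $\langle\cdot,\cdot\rangle$, it
equals $\prod_{i\in\Lambda}(1+tX_i)$, where $X_i$ reverses the spin at $i$. In particular $P$ is
symmetric and positive definite.

\subsection{Laminated model}

A configuration is a sequence of layers $\sigma^\tau\in\Omega$, $\tau\in\Z$. Its formal energy is
\begin{equation}\label{Hlam}
H=\sum_{\tau\in\Z}\Bigl(H_g(\sigma^\tau)
+\lambda\,|\{i:\ \sigma_i^\tau\neq\sigma_i^{\tau+1}\}|\Bigr).
\end{equation}
All layers carry the same couplings. The transfer matrix
$$
T=e^{-\beta H_g/2}\,P\,e^{-\beta H_g/2}
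$$
has positive entries. Hence its largest eigenvalue $\|T\|$ is simple and has a positive unit
eigenvector $\psi$. The model on $\Lambda\times\Z$ has a unique Gibbs distribution, under which
each layer has the distribution
$$
\pi(\sigma)=\psi(\sigma)^2 .
$$

\section{Main result}

Spin glass order means that the correlation $\pi(\sigma_i\sigma_j)$, whose sign depends on the
couplings, stays away from zero at all distances.

\begin{theorem}\label{thlam}
Let $d\geq3$ and $\varepsilon>0$. There exists $c=c(d,\varepsilon)>0$ such that, if
\begin{equation}\label{cond}
e^{-\beta\lambda}\leq\min\{1/2,\ c\beta\},
\end{equation}
then for every cube $\Lambda$, every $H^0$ and all $i,j\in\Lambda$,
$$
\E\bigl[\pi(\sigma_i\sigma_j)^2\bigr]\geq1-\varepsilon .
$$
\end{theorem}

For any fixed $\beta>0$, condition (\ref{cond}) holds for all large $\lambda$.

\begin{corollary}\label{cor}
Let $d\geq3$, let the couplings on $\Z^d$ be identically distributed, and let $H^0=0$. For every
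$\beta>0$ and all $\lambda\geq\lambda_0(\beta,d)$, the laminated model on $\Z^{d+1}$ almost surely
has a Gibbs distribution that is not invariant under the reversal of all spins.
\end{corollary}

The quantum model is given by the operator
\begin{equation}\label{Hq}
\mathcal H=H_g-\Gamma\sum_{i\in\Lambda}X_i,\qquad\Gamma>0,
\end{equation}
on $\R^\Omega$, where $H_g$ acts by multiplication. Thus $\sigma_i$ and $X_i$ are the Pauli
matrices $\sigma_i^z$ and $\sigma_i^x$. By the Perron--Frobenius theorem $\mathcal H$ has a unique
ground state. We denote expectation in it by $\langle\cdot\rangle_\Gamma$.

\begin{theorem}\label{thq}
Let $d\geq3$, $\varepsilon>0$ and $0<\Gamma\leq c(d,\varepsilon)$. Then for every cube $\Lambda$,
every $H^0$ and all $i,j\in\Lambda$,
$$
\E\bigl[\langle\sigma_i\sigma_j\rangle_\Gamma^2\bigr]\geq1-\varepsilon .
$$
In particular, the mean square overlap
$|\Lambda|^{-2}\sum_{i,j}\E[\langle\sigma_i\sigma_j\rangle_\Gamma^2]$ is at least $1-\varepsilon$,
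uniformly in $\Lambda$.
\end{theorem}

If the couplings are symmetrically distributed and $H^0=0$, then reversing $\sigma_i$ together with
the couplings at $i$ gives $\E\langle\sigma_i\sigma_j\rangle_\Gamma=0$ for $i\neq j$. So the order
in Theorem \ref{thq} follows no non-random pattern of signs.

\section{Proof of Theorem \ref{thlam}}

In \cite{PPP} contours are drawn around known ground states. We have no such reference
configuration, so we compare two independent samples $\sigma,\sigma'$ from $\pi$. For a set
$Q\subset\Lambda$ their overlap is
$$
R_Q=|Q|^{-1}\sum_{i\in Q}\sigma_i\sigma_i'.
$$
From now on the word \emph{cube}, except when applied to $\Lambda$, means a three-dimensional cube
parallel to three of the coordinate axes. The theorem will follow from the next estimate.

\begin{proposition}\label{main}
For every $\eta\in(0,1/5]$ there exists $c>0$ such that, under (\ref{cond}), for every $\Lambda$,
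every $H^0$ and every cube $B\subset\Lambda$ whose side $r$ is a power of two,
$$
\E\,(\pi\otimes\pi)\bigl(R_B^2<1-\eta\bigr)\leq\eta\,r^{-1/8}.
$$
\end{proposition}

We first show that $\pi$ is a mixture of well concentrated distributions of very low energy. The
random couplings force these distributions to have almost the same bond averages. The main step is
then to show that a domain wall between two of them would be visible in the bond averages. This is
not immediate, because a wall could be blurred by fluctuations on smaller scales, and it is proved
by descending through the scales.

Throughout the section $t\leq1/2$, the cube $B$ is fixed, and $A$ denotes a subset of $B$. Note that
$|\wh A|\leq3|A|$ and that $\wh A$ is a union of six matchings.

\subsection{Excess free energy}

A \emph{state} is a strictly positive probability distribution $\mu$ on $\Omega$. Let
$m_A(\mu)=(\mu(\sigma_e))_{e\in\wh A}$ be the vector of its bond averages in $A$, and let $m(\mu)$
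be the vector of all its bond averages. Put
$$
\cK(\mu)=\sup_{w>0}\mu\Bigl(\log\frac{w}{Pw}\Bigr),\qquad F(J)=\beta^{-1}\log\|T\|,
$$
where $w$ runs over the positive functions on $\Omega$. The supremum is finite since $Pw\geq w$.

\begin{definition}
The \emph{excess free energy} of a state $\mu$ is
$$
\cE(\mu)=\cE_J(\mu)=\mu(H_g)+\beta^{-1}\cK(\mu)+F(J).
$$
\end{definition}

The quantity $\beta\cE$ is the Donsker--Varadhan functional \cite{DV} of the chain of layers. Thus
$e^{-\beta l\cE(\mu)}$ is the weight of an aggregate of $l$ consecutive layers with empirical
distribution $\mu$. We shall only use the following properties.

\begin{lemma}\label{lemE}
\begin{itemize}
\item[{\rm a)}] If a state has the form $\mu=u\cdot Pu$ with $u>0$, then
$\cK(\mu)=\mu(\log(u/Pu))$.
\item[{\rm b)}] $\cE(\mu)\geq0$ for all states $\mu$, and $\cE(\pi)=0$.
\item[{\rm c)}] The function $F$ is smooth and convex, $|\partial F/\partial J_e|\leq1$, and for all
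$J,J',\mu$,
\begin{equation}\label{subgr}
F(J')\geq F(J)+m(\mu)\cdot(J'-J)-\cE_J(\mu).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
a) The Markov kernel $\Pi(\sigma,\sigma')=P(\sigma,\sigma')u(\sigma')/Pu(\sigma)$ preserves $\mu$.
For $w=u\phi$, Jensen's inequality gives
$$
\mu\Bigl(\log\frac w{Pw}\Bigr)-\mu\Bigl(\log\frac u{Pu}\Bigr)
=\mu(\log\phi-\log\Pi\phi)\leq\mu(\log\phi-\Pi\log\phi)=0 .
$$

b) The function $u=\|T\|^{-1/2}e^{-\beta H_g/2}\psi$ satisfies $u\cdot Pu=\pi$ and
$\log(u/Pu)=-\beta(H_g+F)$. Taking $w=u$ gives $\cE\geq0$, and a) gives $\cE(\pi)=0$.

c) Inequality (\ref{subgr}) is the inequality $\cE_{J'}(\mu)\geq0$. For $\mu=\pi$ it shows that $F$
has at every point a supporting hyperplane with slope $m(\pi)$. Smoothness holds because the
eigenvalue $\|T\|$ is simple.
\end{proof}

\subsection{Splitting of states}

\begin{definition}
A state $\mu$ is \emph{$(K,M)$-concentrated on} $A$ if every function
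\begin{equation}\label{Phi}
\Phi=\sum_{e\in\wh A}v_e\sigma_e+\sum_{i\in A}\tilde v_i\sigma_i
\end{equation}
with real coefficients satisfies $\log\mu(e^{\Phi-\mu(\Phi)})\leq K|v|^2+M|\tilde v|^2$.
\end{definition}

This property passes to subsets of $A$. It implies that the variance of $\sum\tilde v_i\sigma_i$ is
at most $2M|\tilde v|^2$. If $\mu$ and $\mu'$ both have it and $Q\subset A$, then conditioning on
$\sigma'$ gives
\begin{equation}\label{varR}
\mathrm{Var}_{\mu\otimes\mu'}(R_Q)\leq4M/|Q| .
\end{equation}

\begin{definition}
A \emph{splitting} of $\mu$ is a random state $\nu$ that takes finitely many values and has mean
$\mu$. The average over a splitting is denoted by $\Av$. The \emph{variance} of the splitting on
$A$ is $V=\Av|m_A(\nu)-m_A(\mu)|^2$.
\end{definition}

The strength of the vertical interaction enters through the following lemma.

\begin{lemma}\label{lemcomm}
For every $a>0$ there exists $C(a)$ such that, if all coefficients in (\ref{Phi}) are at most $a$
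in absolute value, then for every positive function $u$,
$$
\langle ue^{\Phi},P(ue^{-\Phi})\rangle\leq
\exp\bigl(C(a)\,t\,(|v|^2+|\tilde v|^2)\bigr)\,\langle u,Pu\rangle .
$$
\end{lemma}

\begin{proof}
The ratio of the two scalar products is the mean of $e^{\Phi(\sigma)-\Phi(\sigma')}$ under the
distribution proportional to $u(\sigma)P(\sigma,\sigma')u(\sigma')$. Write $\Phi$ as a sum of seven
parts, one for each matching and one for the sites. By H\"older's inequality it suffices to treat
one part, with $a$ replaced by $7a$. So let the terms of $\Phi$ have disjoint supports.

The ratio is at most the norm of $P^{-1/2}e^\Phi Pe^{-\Phi}P^{-1/2}$. This operator is a tensor
product, with one non-trivial factor for each term $sZ$ of $\Phi$, where $Z=\sigma_i$ or
$Z=\sigma_i\sigma_j$. Let $P_0$ be the corresponding factor of $P$, and put $Y=tX_i$ or
$Y=t(X_i+X_j)$ respectively. Then $Z$ anticommutes with $Y$ and commutes with $P_0-Y$, so
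$$
e^{sZ}P_0e^{-sZ}=P_0+\sinh(2s)\,ZY+(\cosh2s-1)\,Y .
$$
Here $\|Y\|\leq2t$, $\|P_0^{-1}\|\leq4$, and $ZY$ is antisymmetric. For an antisymmetric operator
$S$ we have $\|1+S\|^2=1+\|S\|^2$. Hence the norm of our factor is at most
$$
(1+64t^2\sinh^22s)^{1/2}+8t(\cosh2s-1)\leq1+C(a)ts^2 . \qedhere
$$
\end{proof}

We now introduce a parameter $\kappa\in(0,1)$, to be chosen in Section \ref{secscales}, and put
\begin{equation}\label{defh}
h=C(1/\kappa)\,t/\beta .
\end{equation}

The next lemma says that a state can be split into concentrated ones at a small cost.
Decompositions into concentrated measures, with control of the entropy, are due to Austin \cite{Au}
and Eldan \cite{El}. Our construction adapts the optimality conditions of rate distortion theory
\cite{Be}. The energy bound is an analogue of the IMS localization formula \cite{CFKS}.

\begin{lemma}\label{lemsplit}
Let $K,M\geq\kappa$. Every state $\mu$ has a splitting $\nu$ whose values are $(K,M)$-concentrated
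on $A$ and whose variance $V$ on $A$ satisfies
$$
\Av\cE(\nu)\leq\cE(\mu)+h\Bigl(\frac V{K^2}+\frac{|A|}{M^2}\Bigr).
$$
\end{lemma}

\begin{proof}
Let $f(\sigma)$ be the vector with coordinates $(\sigma_e-\mu(\sigma_e))/\sqrt K$, $e\in\wh A$, and
$(\sigma_i-\mu(\sigma_i))/\sqrt M$, $i\in A$. For $g\in\R^\Omega$ and a vector $y$ put
$$
G(g,y)=\log\bigl\langle e^{(g+y\cdot f)/2},Pe^{(g+y\cdot f)/2}\bigr\rangle-\frac{|y|^2}2,
\qquad\Theta(g)=\max_yG(g,y).
$$
The function $G$ is smooth, and it is convex in $g$. Its gradient in $g$ is the state $\nu_{g,y}$
proportional to $e^{(g+y\cdot f)/2}\cdot Pe^{(g+y\cdot f)/2}$. Its gradient in $y$ is
$\nu_{g,y}(f)-y$. Hence every maximizer satisfies $y=\nu_{g,y}(f)$ and lies in a fixed compact set.

Adding a constant to $g$ adds the same constant to $\Theta(g)$, and $\Theta(g)\geq G(g,0)\geq\max g$.
Since $\mu$ is strictly positive, $\Theta(g)-\mu(g)$ attains its minimum. Fix a minimizer $g$ with
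$\Theta(g)=0$. Then $\mu$ is a subgradient of $\Theta$ at $g$. For a maximum of smooth convex
functions over a compact set of indices, the subdifferential is the convex hull of the gradients of
the functions that attain the maximum \cite[Section D.4.4]{HL}. Therefore $\mu$ is a finite convex
combination
$$
\mu=\sum_yp_y\nu_y,\qquad\nu_y=u_y\cdot Pu_y,\qquad u_y=e^{(g+y\cdot f)/2-|y|^2/4},
$$
over points $y$ with $G(g,y)=0$ and $y=\nu_y(f)$. This is our splitting.

Since $P$ is positive definite, $\langle u_y,Pu_y\rangle=1$ and $G(g,y+2z)\leq0$, the
Cauchy--Schwarz inequality gives, for every vector $z$,
$$
\nu_y(e^{z\cdot f})=\langle u_ye^{z\cdot f},Pu_y\rangle
\leq\langle u_ye^{z\cdot f},P(u_ye^{z\cdot f})\rangle^{1/2}\leq e^{y\cdot z+|z|^2}.
$$
This says that $\nu_y$ is $(K,M)$-concentrated on $A$.

It remains to estimate the energy. Up to a constant, $y\cdot f/2$ has the form (\ref{Phi}) with
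$$
v_e=\frac{\nu_y(\sigma_e)-\mu(\sigma_e)}{2K},\qquad
\tilde v_i=\frac{\nu_y(\sigma_i)-\mu(\sigma_i)}{2M}.
$$
These coefficients are at most $1/\kappa$ in absolute value. By Lemma \ref{lemcomm},
$$
\langle u_ye^{y\cdot f/2},P(u_ye^{-y\cdot f/2})\rangle\leq e^{c_y},\qquad
c_y=\beta h\Bigl(\frac{|m_A(\nu_y)-m_A(\mu)|^2}{K^2}+\frac{|A|}{M^2}\Bigr).
$$
Define $w>0$ by $w^2=\sum_yp_ye^{-c_y}u_y^2$, and put $Z=e^{-g}w^2$. Using
$2\sqrt{Z(\sigma)Z(\sigma')}\leq Z(\sigma)+Z(\sigma')$ and the symmetry of $P$, we get
$$
\langle w,Pw\rangle\leq\langle e^{g/2}Z,Pe^{g/2}\rangle
=\sum_yp_ye^{-c_y}\langle u_ye^{y\cdot f/2},P(u_ye^{-y\cdot f/2})\rangle\leq1 .
$$
Use this $w$ as a test function for $\cK(\mu)$. By Lemma \ref{lemE}a) and Jensen's inequality,
\begin{align*}
\sum_yp_y\bigl(\cK(\nu_y)-c_y\bigr)-\cK(\mu)
&\leq\sum_yp_y\,\nu_y\Bigl(\log\frac{e^{-c_y}u_y\,Pw}{w\,Pu_y}\Bigr)\\
&\leq\log\sum_yp_ye^{-c_y}\Bigl\langle u_y^2,\frac{Pw}w\Bigr\rangle=\log\langle w,Pw\rangle\leq0 .
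\end{align*}
The remaining terms of $\cE$ are affine in the state, and the lemma follows.
\end{proof}

\subsection{Aggregated partition functions}

Let $l>0$ be an aggregation height and $b=\beta l$ the corresponding effective inverse temperature.
Let $\varphi_K$ be the density on $\R^{\wh A}$ of the centred Gaussian distribution with covariance
$K$ times the identity.

\begin{definition}
The \emph{aggregated partition function} of $A$ is
$$
W(A,K,b)=\int_{\R^{\wh A}}\sup_\nu\Bigl[e^{-b\cE(\nu)}\varphi_K\bigl(x-m_A(\nu)\bigr)\Bigr]dx,
$$
where the supremum is taken over all states.
\end{definition}

Taking $\nu=\pi$ shows that $W\geq1$. Roughly speaking, $W$ counts the aggregates of height $l$
whose bond averages can be told apart at resolution $\sqrt K$. It is a weighted form of the Wills
functional, whose use for such counting is studied in \cite{Mo}.

The next lemma replaces the Peierls condition. It plays the role of Wegner's estimate \cite{We} in
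localization theory. As in the work of Aizenman and Wehr \cite{AW}, it rests on the convexity of the
free energy in the disorder. The change of variables is that of Minty \cite{Mi}.

\begin{lemma}\label{lemW}
For all $K,b>0$ we have $\E\,W(A,K,b)\leq\exp\bigl(6|A|/(bK)\bigr)$.
\end{lemma}

\begin{proof}
Fix the couplings outside $\wh A$ and regard $F$ as a function of $J\in\R^{\wh A}$. Let $\rho$ be
the joint density of these couplings, and put $\theta=1/(bK)$. Introduce new variables $(z,a)$ by
$$
J=z-\theta a,\qquad x=\nabla F(z)+a .
$$
This is a smooth bijection, since $z$ is recovered as the unique minimizer of
$\theta F(z)+|z-J-\theta x|^2/2$. Its Jacobian is $\det(1+\theta F''(z))$, where $F''$ is the
Hessian.

Given a state $\nu$, put $p=m_A(\nu)-\nabla F(z)$. Adding (\ref{subgr}) with $J'=z$ to the
inequality $F(J)\geq F(z)+\nabla F(z)\cdot(J-z)$, we get $\cE_J(\nu)\geq\theta\,a\cdot p$. Since
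$x-m_A(\nu)=a-p$,
$$
b\,\cE_J(\nu)+\frac{|x-m_A(\nu)|^2}{2K}\geq\frac{2a\cdot p+|a-p|^2}{2K}\geq\frac{|a|^2}{2K}.
$$
Thus the integrand of $W$ is at most $\varphi_K(a)$, and
$$
\int W\rho(J)\,dJ\leq\int\varphi_K(a)\int\rho(z-\theta a)\det(1+\theta F''(z))\,dz\,da .
$$
Expand the determinant in principal minors, as $\sum_{S\subset\wh A}\theta^{|S|}\det F''_S$. Fix the
coordinates of $z$ outside $S$. The partial gradient $z_S\mapsto\nabla_SF$ takes values in
$[-1,1]^S$. By convexity it is injective on the set where $\det F''_S>0$. Hence
$\int\det F''_S\,dz_S\leq2^{|S|}$. Bound the densities of the coordinates in $S$ by $1$ and
integrate the other densities. The inner integral is then at most
$(1+2\theta)^{|\wh A|}\leq e^{6\theta|A|}$.
\end{proof}

\begin{lemma}\label{lemV}
If $\mu$ is $(K,M)$-concentrated on $A$, then the variance on $A$ of any splitting $\nu$ of $\mu$
satisfies
$$
V\leq6K\bigl(\log W(A,K,b)+b\Av\cE(\nu)\bigr).
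$$
\end{lemma}

\begin{proof}
Put $\xi=m_A(\nu)-m_A(\mu)$. By Jensen's inequality $\Av e^{v\cdot\xi}\leq e^{K|v|^2}$ for all $v$.
Let $s=1/(3K)$ and
$$
p(\xi,x)=\exp\bigl(s\,\xi\cdot x-s^2K|\xi|^2/2\bigr),\qquad Z(x)=\Av p(\xi,x).
$$
A supremum is not less than a weighted average. So, after a shift of $x$,
$$
W\geq\Av\int e^{-b\cE(\nu)}\,\frac{p(\xi,x)}{Z(x)}\,\varphi_K(x-\xi)\,dx .
$$
Take logarithms and apply Jensen's inequality to the joint distribution of $\nu$ and $x$. We have
\begin{align*}
\int\varphi_K(x-\xi)\log p(\xi,x)\,dx&=(s-s^2K/2)|\xi|^2,\\
\int\varphi_K(x-\xi)\log Z(x)\,dx&\leq\log\int\varphi_K(x-\xi)Z(x)\,dx\leq Ks^2|\xi|^2 .
\end{align*}
The last inequality holds because the integral of $\varphi_K(x-\xi)Z(x)$ is the average of
$e^{s\xi'\cdot\xi}$ over an independent copy $\xi'$ of $\xi$. Hence
$\log W\geq-b\Av\cE(\nu)+(s-3s^2K/2)V$, and $s-3s^2K/2=1/(6K)$.
\end{proof}

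\begin{proposition}\label{step}
Let $\mu$ be $(K,M)$-concentrated on $A$, let $K',M'\geq\kappa$, and suppose that
\begin{equation}\label{aggr}
12\,hbK\leq K'^2 .
\end{equation}
Then $\mu$ has a splitting $\nu$ into states that are $(K',M')$-concentrated on $A$, with
\begin{align}
V&\leq12K\bigl(\log W(A,K,b)+b\,\cE(\mu)+bh|A|/M'^2\bigr),\label{stepV}\\
\Av\cE(\nu)&\leq\cE(\mu)+h\bigl(V/K'^2+|A|/M'^2\bigr).\label{stepE}
\end{align}
\end{proposition}

\begin{proof}
Lemma \ref{lemsplit} gives a splitting that satisfies (\ref{stepE}). Substitute (\ref{stepE}) into
Lemma \ref{lemV}. By (\ref{aggr}), the term containing $V$ on the right is at most $V/2$.
\end{proof}

As in \cite{PPP}, the height is constrained from both sides. Lemma \ref{lemW} is useful when $l$ is
large, while (\ref{aggr}) requires $le^{-\beta\lambda}$ to be small compared with $K'^2/K$.

\subsection{Domain walls}

For two states and a cube $Q$ put
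$$
q_Q(\mu,\mu')=(\mu\otimes\mu')(R_Q)=|Q|^{-1}\sum_{i\in Q}\mu(\sigma_i)\mu'(\sigma_i).
$$
We think of $Q$ as crossed by a wall when $q_Q^2$ is not close to $1$. The next lemma shows that a
wall in a cube crosses many smaller cubes.

\begin{lemma}\label{lemwall}
Let $Q$ be a cube of side $Lr'$, where $L$ and $r'\geq2$ are integers. Let
$\vartheta\in[1/2,1]$ and $\delta>0$. If $q_Q^2\leq\vartheta-6\delta$, then $Q$ contains at least
$\delta L^2$ disjoint cubes $Q'$ of side $r'$ with $q_{Q'}^2\leq\vartheta$.
\end{lemma}

\begin{proof}
Divide $Q$ into $L^3$ cells of side $r'$. In each of the three directions the cells form $L^2$
disjoint rods. Mark a rod if it contains a cube $Q'$ of side $r'$, not necessarily a cell, with
$q_{Q'}^2\leq\vartheta$. A unit shift of $Q'$ changes $q_{Q'}$ by at most $2/r'<2\sqrt\vartheta$.
So in an unmarked rod the values of $q$ on all cells have the same sign and exceed $\sqrt\vartheta$
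in absolute value.

Suppose that in each direction fewer than $\delta L^2$ rods are marked. Choose two cells $Q_1,Q_2$
independently and uniformly, and join them by changing the three coordinates in turn. Each of the
three rods used is uniform among the rods of its direction. With probability greater than
$1-3\delta$ none of them is marked, and then $q_{Q_1}q_{Q_2}>\vartheta$. Since $q_Q^2$ is the mean
of $q_{Q_1}q_{Q_2}$, we get $q_Q^2>\vartheta-3\delta(1+\vartheta)\geq\vartheta-6\delta$, a
contradiction.
\end{proof}

\subsection{Descent through the scales}\label{secscales}

Fix $\eta\in(0,1/5]$. For $r=2^n$ put
$$
K(r)=\kappa r^{7/4},\qquad M(r)=\kappa r^{5/2},\qquad b(r)=\kappa^{-1}r^{5/4},
$$
$$
D(r)=2^{\lceil15n/8\rceil},\qquad\delta(r)=r^{-1/100},\qquad r'=2^{\lfloor9n/10\rfloor}.
$$
Thus the aggregation height at scale $r$ is $b(r)/\beta$, and $r'$ is the next smaller scale. The
number $D(r)$ will measure the visible area of a wall. We have
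$$
b(r)K(r)=r^3,\qquad r^{15/8}\leq D(r)\leq\min\{2r^{15/8},r^2\},\qquad
r^{9/10}/2\leq r'\leq r^{9/10}.
$$

The constants are chosen in the following order. First we choose $r_*=r_*(\eta)\geq1$ such that, for
all powers of two $r>r_*$,
\begin{equation}\label{rstar}
r'\geq2,\qquad40\leq\frac{D(r)}{D(r')}\leq\frac{\delta(r)}2\Bigl(\frac r{r'}\Bigr)^2,
\qquad\mbox{and}\qquad7\sum_{2^n>r_*}\delta(2^n)\leq\frac\eta4 .
\end{equation}
This is possible because $D(r)/D(r')$ is within a factor $2$ of $(r/r')^{15/8}$, while
$\delta(r)(r/r')^{1/8}\geq r^{1/400}$. Next we take $\kappa$ small in terms of $\eta$ and $r_*$
only. The finitely many requirements on $\kappa$ are indicated as they arise. Finally we choose $c$
in (\ref{cond}) so that, by (\ref{defh}),
\begin{equation}\label{hsmall}
h\leq\kappa^4/600 .
\end{equation}

Let the side $r_0$ of $B$ be a power of two. Put $r_{k+1}=r_k'$, and stop at the first index
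$\bar k\geq0$ with $r_{\bar k}\leq r_*$. Put
$$
N_k=D(r_0)/D(r_k),\qquad S_k=N_kr_k^{1/16}.
$$
The numbers $N_k$ are integers, and $N_{k+1}\geq40N_k$.

\begin{definition}
The only \emph{admissible family} of level $0$ is $\{B\}$. An admissible family of level $k+1$ is a
set of $N_{k+1}$ disjoint cubes of side $r_{k+1}$ that lie in the cubes of one admissible family of
level $k$. The couplings are \emph{regular} in $B$ if, for every $k<\bar k$, the union $A$ of every
admissible family of level $k$ satisfies
$$
\log W(A,K(r_k),b(r_k))\leq\kappa^{-1/2}S_k .
$$
\end{definition}

\begin{lemma}\label{lemreg}
For small $\kappa$, the couplings fail to be regular in $B$ with probability at most
$\frac\eta2r_0^{-1/8}$.
\end{lemma}

\begin{proof}
The bounds on $D$ give
$\frac12D(r_0)r_k^{-29/16}\leq S_k\leq D(r_0)r_k^{-29/16}$. Consequently
$\sum_{j\leq k}S_j\leq4S_k$ and $S_k\geq r_0^{1/16}/2$.

A cube is determined by a corner. So a family of level $j-1$ gives rise to at most
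$\binom{N_{j-1}r_{j-1}^3}{N_j}\leq r_{j-1}^{3N_j}$ families of level $j$. Since
$r_{j-1}\leq(2r_j)^{10/9}$, the ratio $(\log r_{j-1})/r_j^{1/16}$ is bounded by an absolute
constant. Hence there are at most $e^{C_1S_k}$ families of level $k$, with an absolute constant
$C_1$.

The union of such a family has $|A|=N_kr_k^3$, so Lemma \ref{lemW} gives
$\E W\leq e^{6N_k}\leq e^{6S_k}$. Let $\kappa^{-1/2}\geq2(C_1+6)$. By Markov's inequality the
probability in question is at most
$$
\sum_{k<\bar k}\exp\bigl(-\kappa^{-1/2}S_k/2\bigr)\leq r_0\exp\bigl(-\kappa^{-1/2}r_0^{1/16}/4\bigr).
$$
For small $\kappa$ this is at most $\frac\eta2r_0^{-1/8}$ for all $r_0\geq1$.
\end{proof}

The following lemma is the central step. It says that a wall between concentrated states of low
energy is visible in their bond averages.

\begin{lemma}\label{lemvis}
Let $\kappa$ be small and let the couplings be regular in $B$. Let the states $\mu,\mu'$ be
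$(K(r_0),M(r_0))$-concentrated on $B$, with $\cE(\mu),\cE(\mu')\leq1/b(r_0)$. If
$q_B(\mu,\mu')^2\leq1-\eta/2$, then
$$
|m_B(\mu)-m_B(\mu')|^2\geq\frac{D(r_0)}{4r_*^2}.
$$
\end{lemma}

\begin{proof}
Put $\vartheta_0=1-\eta/2$ and $\vartheta_{k+1}=\vartheta_k+7\delta(r_k)$. By (\ref{rstar}),
$\vartheta_k\leq1-\eta/4$ for $k\leq\bar k$. For each $k\leq\bar k$ we construct states
$\mu_k,\mu_k'$ and an admissible family of level $k$, with union $A_k\subset A_{k-1}$, such that
\begin{itemize}
\item[1)] $\mu_k$ and $\mu_k'$ are $(K(r_k),M(r_k))$-concentrated on $A_k$;
\item[2)] $\cE(\mu_k),\cE(\mu_k')\leq N_k/b(r_k)$;
\item[3)] $q_Q(\mu_k,\mu_k')^2\leq\vartheta_k$ for every cube $Q$ of the family.
\end{itemize}
We start with $\mu_0=\mu$, $\mu_0'=\mu'$ and $A_0=B$.

Suppose that level $k<\bar k$ has been constructed. Write $r=r_k$, $N=N_k$, $A=A_k$, $b=b(r)$,
$K=K(r)$, $K'=K(r')$ and $M'=M(r')$. Then
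$$
K'^2\geq\kappa^2r^{63/20}/16,\qquad M'^2\geq\kappa^2r^{9/2}/32 .
$$
Since $bK=r^3$, condition (\ref{aggr}) follows from (\ref{hsmall}). Apply Proposition \ref{step} to
$\mu_k$ and to $\mu_k'$, and let $\nu,\nu'$ be the two splittings, taken independent. We have
$bh|A|/M'^2\leq32h\kappa^{-3}Nr^{-1/4}\leq N$. By (\ref{stepV}), regularity and 2), the variance of
each splitting satisfies
$$
V\leq12K(\kappa^{-1/2}S_k+2N)\leq36\kappa^{1/2}Nr^{29/16}\leq36\kappa^{1/2}r^{-1/16}D(r_0).
$$
Since $5/4+29/16<63/20$, we also have $bhV/K'^2\leq576h\kappa^{-5/2}N\leq N$. So (\ref{stepE}) gives
$\Av\cE(\nu)\leq3N/b$. By Markov's inequality, each of the bounds
\begin{equation}\label{drift}
\cE(\nu)\leq30N/b,\qquad|m_A(\nu)-m_A(\mu_k)|^2\leq360\kappa^{1/2}r^{-1/16}D(r_0)
\end{equation}
fails with probability at most $1/10$. The same is true for $\nu'$ and $\mu_k'$.

Let $Q$ be a cube of the family. The variable $q_Q(\nu,\nu')$ is a conditional expectation of $R_Q$
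under $\mu_k\otimes\mu_k'$. Its mean is $q_Q(\mu_k,\mu_k')$, and by (\ref{varR}) its variance is at
most $4\kappa r^{-1/2}$. By Chebyshev's inequality, the bound
\begin{equation}\label{keep}
q_Q(\nu,\nu')^2\leq\vartheta_k+\delta(r)=\vartheta_{k+1}-6\delta(r)
\end{equation}
fails with probability at most $16\kappa r^{-1/2}\delta(r)^{-2}\leq16\kappa\leq1/10$, for small
$\kappa$. So the probability that it fails for more than half of the cubes is at most $1/5$.

Hence there are values $\mu_{k+1},\mu_{k+1}'$ of $\nu,\nu'$ for which all four bounds
(\ref{drift}) hold and (\ref{keep}) holds for at least $N/2$ cubes. By Lemma \ref{lemwall} and
(\ref{rstar}), these cubes contain at least $\frac12N\delta(r)(r/r')^2\geq N_{k+1}$ disjoint cubes
of side $r'$ that satisfy 3). We keep exactly $N_{k+1}$ of them. Property 1) holds by construction,
and 2) follows from $30N/b\leq N_{k+1}/b(r')$. This completes the construction.

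At the last level, $M:=M(r_{\bar k})\leq\kappa r_*^{5/2}\leq\eta/100$ for small $\kappa$. By 1), each
spin in $A_{\bar k}$ has variance at most $2M$ under $\mu_{\bar k}$. So there are signs $s_i$ with
$s_i\mu_{\bar k}(\sigma_i)\geq1-2M$, that is, $\mu_{\bar k}(\sigma_i\neq s_i)\leq M$. Define $s_i'$
in the same way for $\mu_{\bar k}'$. If $s_is_i'$ were constant on a cube $Q$ of the family, we
would have $q_Q^2\geq(1-2M)^4>1-\eta/4$, contrary to 3). Hence every cube of the family contains a
bond $e$ with $s_e=-s_e'$, and for this bond
$|\mu_{\bar k}(\sigma_e)-\mu_{\bar k}'(\sigma_e)|\geq2-8M\geq1$. Thus
$$
|m_{A_{\bar k}}(\mu_{\bar k})-m_{A_{\bar k}}(\mu_{\bar k}')|\geq\sqrt{N_{\bar k}}
\geq\sqrt{D(r_0)}/r_* .
$$
The sets $A_k$ decrease. By (\ref{drift}), replacing $\mu_{\bar k},\mu_{\bar k}'$ by $\mu,\mu'$
changes the left side by at most
$$
2\sum_{k<\bar k}\bigl(360\kappa^{1/2}r_k^{-1/16}D(r_0)\bigr)^{1/2}
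\leq38\kappa^{1/4}\sqrt{D(r_0)}\sum_{n\geq0}2^{-n/32}.
$$
For small $\kappa$ this is at most $\sqrt{D(r_0)}/(2r_*)$, and the lemma follows.
\end{proof}

\subsection{Long-range order}

\begin{proof}[Proof of Proposition \ref{main}]
Write $r=r_0$, $b=b(r)$, $K=K(r)$ and $M=M(r)$. Put $K_0=2r^3$, $K_1=r^{17/8}$ and
$$
U=K_0\log W(B,K_0,b)+K_1\log W(B,K_1,b)+\kappa r^{7/4}.
$$
All three terms are non-negative. By Lemma \ref{lemW} and Jensen's inequality,
\begin{equation}\label{EU}
\E\,U\leq12r^3/b+\kappa r^{7/4}=13\kappa r^{7/4}.
\end{equation}

Fix the couplings. A function (\ref{Phi}) on $B$ has at most $4r^3$ terms. So by Hoeffding's lemma
every state, and in particular $\pi$, is $(K_0,K_0)$-concentrated on $B$. We apply Proposition
\ref{step} twice, with $A=B$. First we split $\pi$ into $(K_1,r^3)$-concentrated states $\nu_1$.
Then we split each value of $\nu_1$ into $(K,M)$-concentrated states $\nu$. Condition (\ref{aggr})
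holds both times, since by (\ref{hsmall})
$$
24h\kappa^{-1}r^{17/4}\leq K_1^2,\qquad12h\kappa^{-1}r^{27/8}\leq K^2 .
$$

In the estimates that follow we use (\ref{hsmall}) and $U\geq\kappa r^{7/4}$. As $\cE(\pi)=0$, the
first splitting satisfies
\begin{gather*}
V_1\leq12\bigl(K_0\log W(B,K_0,b)+2h\kappa^{-1}r^{5/4}\bigr)\leq12U,\\
K_1b\Av\cE(\nu_1)\leq h\kappa^{-1}\bigl(12Ur^{-7/8}+r^{3/8}\bigr)\leq U .
\end{gather*}
Averaging (\ref{stepV}) and (\ref{stepE}) over $\nu_1$, we get for the second splitting
\begin{gather*}
\Av V_2\leq12\bigl(K_1\log W(B,K_1,b)+U+h\kappa^{-3}r^{11/8}\bigr)\leq24U,\\
b\Av\cE(\nu)\leq Ur^{-17/8}+24h\kappa^{-3}Ur^{-9/4}+h\kappa^{-3}r^{-3/4}\leq3Ur^{-2}.
\end{gather*}
Thus $\nu$ is a splitting of $\pi$ with variance $V_1+\Av V_2\leq36U$ on $B$.

Let $\nu'$ be an independent copy of $\nu$, and sample $(\sigma,\sigma')$ from $\nu\otimes\nu'$. The
overall distribution of this pair is $\pi\otimes\pi$. Suppose that the couplings are regular in $B$
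and that $R_B^2<1-\eta$. By Lemma \ref{lemvis}, at least one of the following events occurs.
\begin{itemize}
\item[a)] $\cE(\nu)>1/b$ or $\cE(\nu')>1/b$. This has probability at most $6Ur^{-2}$.
\item[b)] $|m_B(\nu)-m_B(\nu')|^2\geq D(r)/(4r_*^2)$. The left side has mean at most $72U$, so this
has probability at most $288r_*^2Ur^{-15/8}$.
\item[c)] $|R_B-q_B(\nu,\nu')|>\eta/4$. By (\ref{varR}) this has probability at most
$64\kappa\eta^{-2}r^{-1/2}$.
\end{itemize}
For regular couplings, $(\pi\otimes\pi)(R_B^2<1-\eta)$ is at most the sum of these three bounds.
Now average over the couplings, using (\ref{EU}) and Lemma \ref{lemreg}:
$$
\E\,(\pi\otimes\pi)(R_B^2<1-\eta)\leq
\Bigl(\frac\eta2+\kappa\bigl(78+3744r_*^2+64\eta^{-2}\bigr)\Bigr)r^{-1/8}.
$$
For small $\kappa$ the right side is at most $\eta r^{-1/8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thlam}]
Let $i,j$ lie in a cube $B\subset\Lambda$ of side $2^n$. Consider the dyadic subcubes of $B$ that
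contain $i$ or $j$, including $B$ and the single sites. By Proposition \ref{main}, with probability
at least
$$
1-2\eta\sum_{k\geq0}2^{-k/8}\geq1-25\eta
$$
with respect to the couplings and the two samples, all these cubes have $R_Q^2\geq1-\eta$, and so
$|R_Q|>7/8$. In such a cube, the sites $x$ where $\sigma_x\sigma_x'$ differs from the sign of $R_Q$
make up less than $1/16$ of the volume. Hence the overlap has the same sign in each of the eight
dyadic parts of $Q$. It follows that $\sigma_i\sigma_i'=\mathrm{sign}\,R_B=\sigma_j\sigma_j'$.

Let $2^n$ be the largest power of two not exceeding the side of $\Lambda$. Any two sites of
$\Lambda$ are joined by at most $2d$ steps, each parallel to an axis and of length at most $2^n-1$.
The ends of each step lie in a cube of side $2^n$ contained in $\Lambda$. Therefore, for all
$i,j\in\Lambda$,
$$
\E\bigl[\pi(\sigma_i\sigma_j)^2\bigr]
=1-2\,\E\,(\pi\otimes\pi)(\sigma_i\sigma_i'\neq\sigma_j\sigma_j')\geq1-100\,d\eta .
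$$
It remains to take $\eta=\min\{1/5,\varepsilon/(100d)\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let (\ref{cond}) hold with $\varepsilon=1/2$. For a finite set $\Delta\subset\Z^{d+1}$ containing
the origin, let $s_\Delta$ be the largest absolute value of the mean spin at the origin, over all
boundary conditions outside $\Delta$. Choose $\Lambda$ so that $\Lambda\times\Z$ contains $\Delta$
and its neighbours, and choose $j\in\Lambda$ with $(j,0)\notin\Delta$. Conditioning on the spins
outside $\Delta$ gives $|\pi(\sigma_0\sigma_j)|\leq s_\Delta$. Hence $\E s_\Delta^2\geq1/2$.

As $\Delta$ increases to $\Z^{d+1}$, $s_\Delta$ decreases to a limit $s$ with $\E s^2\geq1/2$. By
compactness, some Gibbs distribution has mean spin $\pm s$ at the origin. The event that the
corresponding limit is positive at some site is invariant under translations of the couplings and
has positive probability. By ergodicity it has probability one.
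\end{proof}

\section{Quantum Edwards--Anderson model}

\subsection{Limit of continuous time}

Condition (\ref{cond}) has the right form for the Suzuki--Trotter limit \cite{Su}, in which the
vertical axis becomes imaginary time.

\begin{proof}[Proof of Theorem \ref{thq}]
Fix $\Lambda$, $H^0$ and $\Gamma\leq c$. For $0<\beta\leq1/(2\Gamma)$ define $\lambda$ by
$e^{-\beta\lambda}=\beta\Gamma$. Then (\ref{cond}) holds. For fixed couplings,
$$
T=e^{-\beta H_g/2}\prod_{i\in\Lambda}(1+\beta\Gamma X_i)\,e^{-\beta H_g/2}
=1-\beta\mathcal H+O(\beta^2),\qquad\beta\to0 .
$$
Thus $\psi$ is the lowest eigenvector of the symmetric matrix $(1-T)/\beta$, which converges to
$\mathcal H$. The lowest eigenvalue of $\mathcal H$ is simple, so $\psi$ converges to the ground
state, and $\pi(\sigma_i\sigma_j)\to\langle\sigma_i\sigma_j\rangle_\Gamma$. Theorem \ref{thlam} and
bounded convergence complete the proof.
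\end{proof}

\subsection{Phase transition}

Suppose that $H^0=0$ and that the couplings are bounded, $|J_e|\leq\bar J$. Ginibre's inequality
\cite{Gi}, applied to the laminated model before the limit, bounds
$|\langle\sigma_i\sigma_j\rangle_\Gamma|$ by the same correlation in the homogeneous ferromagnet
with coupling $\bar J$. For large $\Gamma$ the latter decays exponentially \cite{BG}. Together with
Theorem \ref{thq}, this shows that for $d\geq3$ the ground state passes from a paramagnetic phase to
a spin glass phase as $\Gamma$ decreases. This applies, for example, to couplings uniform on
$[-1,1]$.

\begin{remark}
The case $d=2$, studied numerically in \cite{RY,BGMP}, remains open. At scale $r$ the descent needs
$K\gg r$, so that the variance of a splitting is small compared with the area of a wall. It also
needs $K$ to be small compared with this area, which is about $r^{d-1}$, in order to pay for the
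choice of the admissible family. These requirements are compatible only for $d>2$. Couplings
$\pm J$ are not covered either, since Lemma \ref{lemW} needs a density. Finally, the vertical
interaction is essential in Lemma \ref{lemsplit}, so the proof gives no information on a single
classical layer at positive temperature.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AKN} M.~Aizenman, A.~Klein, C.~Newman, Percolation methods for disordered quantum Ising
models, in \emph{Phase Transitions: Mathematics, Physics, Biology} (R.~Koteck\'y, ed.), World
Scientific, 1993.

\bibitem{AW} M.~Aizenman, J.~Wehr, Rounding effects of quenched randomness on first-order phase
transitions, \emph{Comm. Math. Phys.} 130 (1990).

\bibitem{Au} T.~Austin, Measure concentration and the weak Pinsker property, \emph{Publ. Math.
IH\'ES} 128 (2018).

\bibitem{Be} T.~Berger, \emph{Rate Distortion Theory}, Prentice-Hall, 1971.

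\bibitem{BGMP} M.~Bernaschi, I.~Gonz\'alez-Adalid Pemart\'{\i}n, V.~Mart\'{\i}n-Mayor, G.~Parisi, The
quantum transition of the two-dimensional Ising spin glass, \emph{Nature} 631 (2024);
arXiv:2310.07486.

\bibitem{BG} J.~E.~Bj\"ornberg, G.~R.~Grimmett, The phase transition of the quantum Ising model is
sharp, \emph{J. Stat. Phys.} 136 (2009).

\bibitem{BKU} C.~Borgs, R.~Koteck\'y, D.~Ueltschi, Low temperature phase diagrams for quantum
perturbations of classical spin systems, \emph{Comm. Math. Phys.} 181 (1996).

\bibitem{Ch} S.~Chatterjee, Spin glass phase at zero temperature in the Edwards--Anderson model,
arXiv:2301.04112.

\bibitem{CE} P.~Collet, J.-P.~Eckmann, A spin glass with random couplings, \emph{Comm. Math. Phys.}
93 (1984).

\bibitem{CFKS} H.~Cycon, R.~Froese, W.~Kirsch, B.~Simon, \emph{Schr\"odinger Operators}, Springer,
1987.

\bibitem{DFF} N.~Datta, R.~Fern\'andez, J.~Fr\"ohlich, Low-temperature phase diagrams of quantum
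lattice systems I, \emph{J. Stat. Phys.} 84 (1996).

\bibitem{DV} M.~D.~Donsker, S.~R.~S.~Varadhan, Asymptotic evaluation of certain Markov process
expectations for large time I, \emph{Comm. Pure Appl. Math.} 28 (1975).

\bibitem{EA} S.~F.~Edwards, P.~W.~Anderson, Theory of spin glasses, \emph{J. Phys. F} 5 (1975).

\bibitem{El} R.~Eldan, Taming correlations through entropy-efficient measure decompositions with
applications to mean-field approximation, \emph{Probab. Theory Related Fields} 176 (2020).

\bibitem{Gi} J.~Ginibre, General formulation of Griffiths' inequalities, \emph{Comm. Math. Phys.} 16
(1970).

\bibitem{GBH} M.~Guo, R.~N.~Bhatt, D.~A.~Huse, Quantum critical behavior of a three-dimensional
Ising spin glass in a transverse magnetic field, \emph{Phys. Rev. Lett.} 72 (1994).

\bibitem{HL} J.-B.~Hiriart-Urruty, C.~Lemar\'echal, \emph{Fundamentals of Convex Analysis},
Springer, 2001.

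\bibitem{King} A.~D.~King et al., Quantum critical dynamics in a 5,000-qubit programmable spin
glass, \emph{Nature} 617 (2023).

\bibitem{LMRW} H.~Leschke, C.~Manai, R.~Ruder, S.~Warzel, Existence of replica-symmetry breaking in
quantum glasses, \emph{Phys. Rev. Lett.} 127 (2021); arXiv:2106.00500.

\bibitem{Mi} G.~J.~Minty, Monotone (nonlinear) operators in Hilbert space, \emph{Duke Math. J.} 29
(1962).

\bibitem{Mo} J.~Mourtada, Universal coding, intrinsic volumes, and metric complexity,
arXiv:2303.07279.

\bibitem{PPP} E.~Pechersky, E.~Petrova, S.~Pirogov, Phase transition of laminated models at any
temperature, arXiv preprint, February 2010.

\bibitem{Pei} Y.~R.~Pei, Positive-temperature spin-glass order on the three-dimensional
Migdal--Kadanoff lattice, arXiv:2609.38220.

\bibitem{PS} S.~A.~Pirogov, Ya.~G.~Sinai, Phase diagrams of classical lattice systems,
\emph{Theor. Math. Phys.} 25 (1975) and 26 (1976).

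\bibitem{RY} H.~Rieger, A.~P.~Young, Zero-temperature quantum phase transition of a two-dimensional
Ising spin glass, \emph{Phys. Rev. Lett.} 72 (1994).

\bibitem{Su} M.~Suzuki, Relationship between $d$-dimensional quantal spin systems and
$(d+1)$-dimensional Ising systems, \emph{Prog. Theor. Phys.} 56 (1976).

\bibitem{TH} M.~J.~Thill, D.~A.~Huse, Equilibrium behaviour of quantum Ising spin glass,
\emph{Physica A} 214 (1995).

\bibitem{We} F.~Wegner, Bounds on the density of states in disordered systems, \emph{Z. Phys. B} 44
(1981).

\end{thebibliography}
\end{document}
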